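\documentclass[leqno,11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[mathcal]{eucal}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{ThmAlpha}{Theorem}
\renewcommand{\theThmAlpha}{\Alph{ThmAlpha}}
\newtheorem{CorAlpha}[ThmAlpha]{Corollary}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem*{theorem*}{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem*{definition*}{Definition}
\newtheorem{construction}[equation]{Construction}
\newtheorem{notation}[equation]{Notation}
\newtheorem{recollection}[equation]{Recollection}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\newtheorem{warning}[equation]{Warning}
\newtheorem*{remark*}{Remark}
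\renewcommand{\theenumi}{\alph{enumi}}

\newcommand{\K}{\mathcal{K}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\unit}{\mathbf{1}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\quot}{/\!\!/}
\DeclareMathOperator{\CAlg}{CAlg}
\DeclareMathOperator{\Conf}{Conf}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\fpmod}{mod}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Spc}{Spc}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\cofib}{cofib}
\DeclareMathOperator{\gr}{gr}
\newcommand{\ev}{\mathrm{ev}}
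\newcommand{\coev}{\mathrm{coev}}

\begin{document}

\title{The Chromatic Nullstellensatz for 2-Rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a Nullstellensatz for arbitrary rigid 2-rings at every finite chromatic height. Each homological prime of height $n$ is realized, uniquely up to common refinement, by a symmetric monoidal functor to a local 2-ring which has a single homological prime of height $n$ and in which the endomorphism ring of the unit is a Lubin--Tate theory. These functors jointly detect nilpotence. This extends a theorem of Barthel, Hyslop, and Ramzi from height $0$ to all finite heights, and the nilpotence theorem of Burklund, Schlank, and Yuan from commutative ring spectra to rigid 2-rings. The proof rests on a general property of $T(n)$-local symmetric monoidal $\infty$-categories: after tensoring with a type $n$ complex, every weak ring generates the same thick tensor ideal as some commutative algebra. We deduce this by showing that the free $\bE_\infty$-algebra on a multiple of a type $n$ complex is a retract of the free $\bE_m$-algebra, where $m$ depends only on the complex.
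\end{abstract}

\subjclass[2020]{18F99, 18G80, 55P43, 55P60}
\maketitle

\section{Introduction}

\subsection{Overview}

The points of an affine scheme can be described from the inside, as prime ideals, or from the outside, as maps to algebraically closed fields. The agreement of the two descriptions allows one to test statements about a ring one field at a time.

\begin{theorem*}[Nullstellensatz]
The prime ideals of a commutative ring $R$ correspond bijectively to the maps from $R$ to algebraically closed fields, taken up to common extension. An element of $R$ is nilpotent if and only if every such map sends it to zero.
\end{theorem*}

Higher Zariski geometry, introduced by Aoki, Barthel, Chedalavada, Schlank, and Stevenson \cite{ABCSS}, replaces rings by \emph{2-rings}, that is, by small idempotent-complete stably symmetric monoidal $\infty$-categories. It attaches to a 2-ring $\K$ a locally 2-ringed space $\Spec\K$ whose points are the primes $\cP$ of the Balmer spectrum $\Spc\K$ and whose stalks are the quotients $\K/\cP$. The theory thus has local rings, but it does not come with residue fields. The search for these goes back to Balmer \cite[\S 4.3]{BalICM}. For rigid $\K$, abelian residue fields were constructed in \cite{BKS,BalNil}. They are indexed by the \emph{homological spectrum} $\Spc^h\K$, which surjects onto $\Spc\K$, but they are not 2-rings.

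The description of points from the outside is known in two cases. For rational rigid $\K$, Barthel, Hyslop, and Ramzi identify the homological primes with the maps to Nullstellensatzian 2-rings \cite[Theorem E]{BHR}. For $\K=\Perf_R$ with $R$ a $T(n)$-local commutative ring spectrum, Burklund, Schlank, and Yuan prove that the maps from $R$ to the Lubin--Tate theories $E_n(k)$ of algebraically closed fields jointly detect nilpotence \cite{BSY}. The first result uses that rational symmetric powers are retracts of tensor powers. The second uses the structure of power operations on homotopy groups, and these see only the part of a 2-ring generated by the unit.

For a general rigid 2-ring, the points constructed in \cite[Theorems C and F]{BHR} are $\bE_m$-monoidal for finite $m$, and so lie outside higher Zariski geometry. It is also shown there that a prime of positive height need not be the image of any rigid 2-ring with a one-point spectrum. At finite height this has a simple cause: by a theorem of Hahn \cite{Hahn}, a commutative ring spectrum which is nonzero at height $n$ is nonzero at all lower heights. The most one can ask for is therefore a 2-ring shaped like $\Perf_{E_n(k)}$, with one closed point of height $n$ and all other points of lower height. The goal of this paper is to show that such points always exist.

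\begin{theorem*}[Chromatic Nullstellensatz for 2-Rings]
Let $\K$ be a rigid 2-ring and let $0\le n<\infty$. The homological primes of $\K$ of height $n$ correspond bijectively to the geometric points $\K\to\F$ of height $n$, taken up to common refinement. These points jointly detect $T(n)$-local nilpotence.
\end{theorem*}

No finiteness or growth condition is imposed on $\K$. The restriction to finite height is necessary, see Warning \ref{warn:infinite}.

\subsection{Geometric points}

Fix a prime $p$, a height $n$, and a finite spectrum $V$ of type $n$. We write $\K_{T(n)}$ for the $T(n)$-localization of $\Ind(\K)$, and $\Spc^h_n\K$ for the set of homological primes of height $n$. Following \cite{BSY}, a commutative algebra $A$ is \emph{Nullstellensatzian} if it is nonzero and every nonzero compact commutative $A$-algebra admits an $A$-algebra map to $A$. The terminology below is borrowed from Hyslop \cite{Hys}, who uses it at height $0$.

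\begin{definition*}
A rigid 2-ring $\F$ is \emph{Nullstellensatzian-like of height $n$} if its unit is $T(n)$-local and is Nullstellensatzian in $\CAlg(\F_{T(n)})$. A \emph{geometric point of height $n$} of $\K$ is a map of 2-rings $\xi\colon\K\to\F$ with $\F$ of this kind. A \emph{common refinement} of $\K\to\F$ and $\K\to\F'$ is a third such point which factors through both.
\end{definition*}

It is formal that a 2-ring with $\K_{T(n)}\neq0$ has at least one geometric point. The difficulty is to show that these 2-rings behave like points, and that there are enough of them. Recall that a \emph{weak ring} is an object $R$ with a map $\eta\colon\unit\to R$ such that $R\otimes\eta$ is a split monomorphism.

\begin{ThmAlpha}\label{thm:fields}
Let $\F$ be Nullstellensatzian-like of height $n$.
\begin{enumerate}
\item Tensoring with any nonzero weak ring is conservative on $\F_{T(n)}$. In particular, $\F_{T(n)}$ has no nontrivial smashing localizations.
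\item $\F$ is local and has exactly one homological prime of height $n$. This prime lies over the closed point of $\Spc\F$, and all others have smaller height.
\item $\End_{\F}(\unit)\simeq E_n(k)$ for an algebraically closed field $k$.
\end{enumerate}
\end{ThmAlpha}

Part (c) is a direct consequence of \cite{BSY}. By part (b), a geometric point $\xi\colon\K\to\F$ determines a prime $\fb_\xi\in\Spc^h_n\K$, namely the image of the unique height $n$ prime of $\F$.

\begin{ThmAlpha}\label{thm:points}
Let $\K$ be a rigid 2-ring. Every element of $\Spc^h_n\K$ is of the form $\fb_\xi$ for a geometric point $\xi$ of height $n$. Two such points $\xi,\xi'$ satisfy $\fb_\xi=\fb_{\xi'}$ if and only if they admit a common refinement.
\end{ThmAlpha}

In particular, every stalk $\K/\cP$ of finite height admits a conservative map to a Nullstellensatzian-like 2-ring, see Corollary \ref{cor:stalk}. We also obtain the second half of the Nullstellensatz.

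\begin{CorAlpha}\label{cor:nilp}
Let $f$ be a morphism in a rigid 2-ring $\K$.
\begin{enumerate}
\item The map $T(n)\otimes f^{\otimes j}$ is null for some $j$ if and only if, for every geometric point $\xi$ of height $n$, the map $V\otimes\xi(f)^{\otimes j}$ is null for some $j$.
\item Suppose that the unit of $\K$ is $L_n^f$-local. Then $f$ is $\otimes$-nilpotent if and only if $\xi(f)$ is $\otimes$-nilpotent for every geometric point $\xi$ of height at most $n$.
\end{enumerate}
\end{CorAlpha}

\subsection{Commutative envelopes}

Homological primes are represented by weak rings, whereas maps of 2-rings give rise to commutative algebras. Our main technical result passes from the former to the latter. It requires neither rigidity nor compact generation. By a \emph{$T(n)$-local category} we mean a presentably symmetric monoidal $\infty$-category under $\Sp_{T(n)}$.

\begin{ThmAlpha}\label{thm:envelope}
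There is an integer $N$, depending only on $V$, with the following property. Let $R$ be a weak ring in a $T(n)$-local category $\C$, and let $\iota\colon J\to\unit$ be the fiber of its unit. Then there is a commutative algebra $A\in\CAlg(\C)$ such that:
\begin{enumerate}
\item the map $R\to R\otimes A$ is a split monomorphism;
\item the map $A\otimes V\otimes\iota^{\otimes N}$ is null.
\end{enumerate}
Consequently $R\otimes V$ and $A\otimes V$ generate the same thick tensor ideal, and $R$ and $A$ have the same Bousfield class in $\C$.
\end{ThmAlpha}

We call $A$ a \emph{commutative envelope} of $R$. The case $\C=\Sp_{T(n)}$ already says that every homotopy ring spectrum is $T(n)$-locally Bousfield equivalent to an $\bE_\infty$-ring. For Morava $K$-theory this is the familiar relation between $K(n)$ and $E_n$, and the theorem provides a counterpart of that relation for every weak ring.

\subsection{Configuration spaces and periodicity}

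Burklund's theorem on quotients \cite{Bur} makes the cofiber of $\iota^{\otimes(m+1)}$ into an $\bE_m$-algebra. This is the main input for the $\bE_m$-monoidal points of \cite{BHR}. The exponent grows with $m$, so the construction does not reach $m=\infty$. We show that $T(n)$-locally a single finite $m$ is enough.

\begin{ThmAlpha}\label{thm:split}
There is an integer $m\geq1$, depending only on $V$, with the following property. For every $T(n)$-local category $\C$, every object $W\in\C$ of the form $V\otimes Z$, and every $k\geq0$, the projection
\[
\Conf_k(\bR^m)_+\otimes W^{\otimes k}\longrightarrow W^{\otimes k}
\]
admits a section in $\Fun(B\Sigma_k,\C)$. In particular, the map from the free $\bE_m$-algebra on $W$ to the free $\bE_\infty$-algebra on $W$ admits a section in $\C$.
\end{ThmAlpha}

If $m$ is allowed to depend on $k$, this follows from Kuhn's Tate vanishing theorem \cite{Kuhn04}. The content is the uniformity in $k$, which we extract from an unstable $v_n$-self map. Using such a map to trivialize unstable structure is an idea of Bousfield and Kuhn, see \cite{Kuhn06}, and it is applied to the cochains on a type $n$ complex by Behrens and Rezk \cite{BR}. The closest earlier statement known to us is Mathew's uniform nilpotence lemma \cite[Appendix B]{Heuts}, which concerns the suspension maps between extended powers.

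\subsection{Outline of present work}

Section \ref{sec:recall} collects what we need about homological primes. In Section \ref{sec:powers} we prove Theorem \ref{thm:split}. Section \ref{sec:envelopes} derives from it a Thom isomorphism for commutative quotients, and then Theorem \ref{thm:envelope}. Section \ref{sec:points} contains the proofs of Theorems \ref{thm:fields} and \ref{thm:points} and of Corollary \ref{cor:nilp}.

\subsection{Conventions and Notation}

Our terminology for 2-rings follows \cite{ABCSS}, and for higher algebra \cite{HA}.
\begin{enumerate}
\item A 2-ring is \emph{rigid} if all of its objects are dualizable, and \emph{local} if its zero ideal is prime.
\item For $n\geq1$, $V$ is a finite $p$-power torsion spectrum of type $n$. For $n=0$ it is the sphere. We use the same symbol for a spectrum and for its image in a presentably symmetric monoidal stable $\infty$-category.
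\item $L_n^f$ is the finite localization of $\Sp$ away from the finite spectra which are $K(i)$-acyclic for all $0\le i\le n$. We take $T(n)=L_n^f(V\otimes V^\vee)$, which is a ring spectrum. For $n=0$, $E_0(k)$ denotes $k[u^{\pm1}]$ with $k$ of characteristic zero.
\item The maps $\coev\colon\unit\to V\otimes V^\vee$ and $\ev\colon V\otimes V^\vee\to\unit$ form a duality datum. By the triangle identities, $V\otimes\coev$ is a split monomorphism and $V\otimes\ev$ is a split epimorphism.
\item A map in a compactly generated stable $\infty$-category is \emph{phantom} if its composite with every map out of a compact object is null.
\end{enumerate}

\section{Homological Primes of Finite Height}\label{sec:recall}

In this section we recall the parts of Balmer's theory of homological support that will be used later, and we relate them to $T(n)$-localization. None of this material is new.

\subsection{Localization at \texorpdfstring{$T(n)$}{T(n)}}

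\begin{recollection}\label{rec:local}
The object $V$ is a compact generator of $\Sp_{T(n)}$. Hence $V\otimes-$ is conservative on every $T(n)$-local category.

For a rigid 2-ring $\K$, the $T(n)$-local category $\K_{T(n)}=\Sp_{T(n)}\otimes\Ind(\K)$ is the Bousfield localization of $\Ind(\K)$ at $T(n)$. We denote the localization functor by $L$. The category $\K_{T(n)}$ is compactly generated by the objects $L(V\otimes x)$ for $x\in\K$. In particular its compact objects are dualizable. The inclusion into $\Ind(\K)$ is lax symmetric monoidal, so weak rings and commutative algebras in $\K_{T(n)}$ may be regarded as such in $\Ind(\K)$.

For $A\in\CAlg(\K_{T(n)})$ we write $\K_A=\Mod_A(\Ind(\K))^\omega$. This is a rigid 2-ring under $\K$ with $T(n)$-local unit, and $(\K_A)_{T(n)}\simeq\Mod_A(\K_{T(n)})$.
\end{recollection}

\subsection{Homological support}

\begin{recollection}\label{rec:hom}
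Let $\K$ be a rigid 2-ring. Write $X\mapsto\widehat X$ for the restricted Yoneda functor from $\Ind(\K)$ to the abelian category of additive presheaves on the homotopy category of $\K$. It is symmetric monoidal and homological, and each $\widehat X$ is flat. The finitely presented presheaves form an abelian subcategory $\fpmod\K$, and $\Spc^h\K$ is the set of its maximal proper Serre tensor ideals. We use the following facts from \cite[\S3]{BKS}, \cite{BalNil}, and \cite[Construction 2.11, Theorems 4.5 and 4.7, Corollary 5.13]{BalSupp}.
\begin{enumerate}
\item To each $\fb\in\Spc^h\K$ is attached a pure-injective weak ring $E_\fb\in\Ind(\K)$ such that $\fb=\{M\in\fpmod\K\mid\widehat{E}_\fb\otimes M=0\}$.
\item The support $\Supp(R)=\{\fb\mid E_\fb\otimes R\neq0\}$ of a weak ring $R\in\Ind(\K)$ is empty only if $R=0$. One has $\Supp(R\otimes R')=\Supp(R)\cap\Supp(R')$ and $\Supp(E_\fb)=\{\fb\}$.
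\item The map $\phi\colon\Spc^h\K\to\Spc\K$ given by $\phi(\fb)=\{x\mid\widehat x\in\fb\}$ is natural and surjective, and $\Supp(x\otimes x^\vee)=\phi^{-1}(\supp x)$ for $x\in\K$.
\item Let $\xi\colon\K\to\K'$ be a map of rigid 2-rings, and let $\xi_*$ be right adjoint to $\Ind(\xi)$. Then the image of $\Spc^h\K'\to\Spc^h\K$ is $\Supp(\xi_*\unit)$.
\end{enumerate}
\end{recollection}

\begin{definition}
A homological prime $\fb$ has \emph{height $n$} if $\phi(\fb)$ contains every $L_n^f$-acyclic finite spectrum and does not contain $V$. Equivalently, its image in $\Spc\Sp^\omega$ is the kernel of $K(n)$-homology. For a weak ring $R$ we put $\Supp_n(R)=\Supp(R)\cap\Spc^h_n\K$.
\end{definition}

Heights are preserved by the maps on homological spectra induced by maps of 2-rings.

\begin{lemma}\label{lem:height}
Let $R\in\Ind(\K)$ be a weak ring. Then $LR\neq0$ if and only if $\Supp_n(R)\neq\varnothing$. A prime $\fb$ of height $n$ lies in $\Supp_n(R)$ if and only if $L(E_\fb\otimes R)\neq0$.
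\end{lemma}
\begin{proof}
Since $LR=0$ if and only if $T(n)\otimes R=0$, both claims follow from Recollection \ref{rec:hom}(b) once we know that $\Supp(T(n))=\Spc^h_n\K$. If $\fb$ has height $n$, then $E_\fb$ is $L_n^f$-local, and so $E_\fb\otimes T(n)\simeq E_\fb\otimes V\otimes V^\vee\neq0$. If $V\in\phi(\fb)$, then $E_\fb\otimes T(n)=0$. In the remaining case $\fb\in\Supp(W\otimes W^\vee)$ for some $L_n^f$-acyclic finite spectrum $W$. As $W\otimes T(n)=0$, the tensor product formula gives $\fb\notin\Supp(T(n))$.
\end{proof}

The next lemma is a variant of the argument behind Balmer's nilpotence theorem \cite{BalNil}.

\begin{lemma}\label{lem:mono}
Let $f\colon\unit\to y$ be a map in $\K$, and let $T$ be either $\unit$ or $T(n)$. Suppose that $T\otimes f^{\otimes j}$ is not null for any $j$. Then $E_\fb\otimes f$ is a split monomorphism for some $\fb\in\Spc^h\K$. If $T=T(n)$, then $\fb$ can be chosen of height $n$.
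\end{lemma}
\begin{proof}
Let $\mathcal S$ consist of those $M\in\fpmod\K$ for which $M\otimes\widehat T\otimes\widehat f^{\otimes j}=0$ for some $j$. By flatness, $\mathcal S$ is a Serre tensor ideal; for an extension one adds the exponents. It is proper. Indeed, if $\widehat T\otimes\widehat f^{\otimes j}=0$, then $\unit\to T\otimes y^{\otimes j}$ is null, and so is its $T$-linear extension $T\otimes f^{\otimes j}$. Choose $\fb\supseteq\mathcal S$.

Flatness of $\widehat y$ gives $\ker(\widehat f)\otimes\widehat f=0$, so $\ker(\widehat f)\in\fb$. This kernel is the image of $\widehat\epsilon$, where $\epsilon$ is the fiber of $f$. Hence $E_\fb\otimes\epsilon$ is phantom. Its target $E_\fb$ is pure-injective, so it is null and $E_\fb\otimes f$ splits.

If $T=T(n)$, then $\mathcal S$ contains the $L_n^f$-acyclic finite spectra. It also contains the kernel of $\widehat{\coev}$, which is annihilated by $\widehat V$. Since $\fb$ is proper it cannot contain $\widehat V$ as well, so it has height $n$.
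\end{proof}

\section{Extended Powers of Type \texorpdfstring{$n$}{n} Objects}\label{sec:powers}

This section is devoted to the proof of Theorem \ref{thm:split}. We first restate it in terms of fat diagonals. Tate vanishing then gives a bound which depends on the arity, and periodicity removes the dependence.

The theorem is clear for $k\le1$. For $n=0$ it holds with $m=1$, since a rational section is obtained by averaging over $\Sigma_k$. We therefore assume $n\geq1$ and $k\geq2$ throughout this section.

\subsection{Fat diagonals}

\begin{construction}
For a pointed simplicial set $U$, let $\Delta_kU\subseteq U^{\wedge k}$ consist of the base point and the simplices $u_1\wedge\dots\wedge u_k$ with $u_i=u_j$ for some $i\neq j$. We write
\[
\delta_U\colon\Delta_kU\longrightarrow U^{\wedge k}
\]
for the inclusion. It is $\Sigma_k$-equivariant and natural in $U$. Via suspension spectra we regard it as a morphism in $\Fun(B\Sigma_k,\C)$ for any $T(n)$-local category $\C$.
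\end{construction}

\begin{lemma}\label{lem:invariance}
The functor $\Delta_k$ preserves weak equivalences and $T(n)$-equivalences.
\end{lemma}
\begin{proof}
For a partition $\lambda$ of $\{1,\dots,k\}$, the simplices which are constant on the blocks of $\lambda$ form a copy of a smash power of $U$ inside $U^{\wedge k}$. These subobjects are closed under intersection, and $\Delta_kU$ is the union of those with $\lambda$ nondiscrete. Smash powers preserve both kinds of equivalence. By induction on the number of terms, using the Mayer--Vietoris pushout squares, so does any union of these subobjects.
\end{proof}

In particular $\delta_U$ is natural on the $\infty$-category of pointed spaces.

\begin{lemma}\label{lem:duality}
Let $a\geq1$ and $M\in\Fun(B\Sigma_k,\C)$. The projection $\Conf_k(\bR^a)_+\otimes M\to M$ admits a section if and only if $\delta_{S^a}\otimes M$ is null.
\end{lemma}
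\begin{proof}
Let $\rho=\bR^k$ be the permutation representation, so that $(S^a)^{\wedge k}=S^{a\rho}$. The cofiber of $\delta_{S^a}$ is the one-point compactification of the open subset $\Conf_k(\bR^a)\subseteq a\rho$. Apply equivariant Atiyah duality \cite[III.5]{LMS} to the complement of an invariant regular neighborhood of $\Delta_kS^a$. It identifies the collapse map $S^{a\rho}\to\cofib(\delta_{S^a})$ with $S^{a\rho}\otimes\pi^\vee$, where $\pi\colon\Conf_k(\bR^a)_+\to S^0$ is the projection.

Let $e\colon S^0\to\cofib(\pi)$ be the canonical map. Passing to fibers gives $\delta_{S^a}\simeq S^{a\rho}\otimes e^\vee$, and $S^{a\rho}$ is invertible. The maps $e^\vee\otimes M$ and $e\otimes M$ are adjoint, so one is null if and only if the other is. Finally, $e\otimes M$ is null if and only if $\pi\otimes M$ admits a section.
\end{proof}

\subsection{A bound depending on the arity}

\begin{lemma}\label{lem:nonuniform}
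Let $U$ be a finite pointed complex whose suspension spectrum is $p$-power torsion of type $n$. Then $\delta_{S^a}\otimes U^{\wedge k}$ is null in $\Fun(B\Sigma_k,\Sp_{T(n)})$ for all sufficiently large $a$.
\end{lemma}
\begin{proof}
We first show that $U^{\wedge k}$ is compact in $\Fun(B\Sigma_k,\Sp_{T(n)})$. By Kuhn's theorem \cite[Theorem 1.5]{Kuhn04}, homotopy fixed points for a finite group agree with homotopy orbits in $\Sp_{T(n)}$, and therefore preserve colimits. Since $U$ is compact in $\Sp_{T(n)}$, it follows that $U$ with the trivial action is compact in $\Fun(B\Sigma_k,\Sp_{T(n)})$.

Now view $U^{\wedge k}$ as a finite genuine $\Sigma_k$-spectrum. Its geometric fixed points for any subgroup are a positive smash power of $U$, and so have the same support as $U$ in $\Spc\Sp^\omega$. By \cite[Theorem 4.9]{BS}, every prime of the category of finite genuine $\Sigma_k$-spectra is the preimage of a prime of $\Sp^\omega$ under a geometric fixed point functor. Hence $U^{\wedge k}$ has the same support as $U$ with the trivial action, and lies in the thick tensor ideal that the latter generates. The functor to $\Fun(B\Sigma_k,\Sp_{T(n)})$ is exact and symmetric monoidal, and compact objects are closed under tensoring with dualizable ones. Thus $U^{\wedge k}$ is compact.

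The colimit over $a$ of the spaces $\Conf_k(\bR^a)$ is contractible. By compactness, the identity of $U^{\wedge k}$ lifts to $\Conf_k(\bR^a)_+\otimes U^{\wedge k}$ for all large $a$. We conclude by Lemma \ref{lem:duality}.
\end{proof}

\subsection{The uniform bound}

\begin{proposition}\label{prop:null}
Let $U$ be as in Lemma \ref{lem:nonuniform}, and suppose that there is a map of pointed spaces $v\colon\Sigma^dU\to U$ with $d>0$ which is a $T(n)$-equivalence. Then $\delta_U$ is null in $\Fun(B\Sigma_k,\Sp_{T(n)})$ for every $k\geq2$.
\end{proposition}
\begin{proof}
Fix $k$, and choose a multiple $a$ of $d$ large enough for Lemma \ref{lem:nonuniform}. If two simplices of $S^a\wedge U$ away from the base point agree, then so do their $S^a$-coordinates. Hence $\delta_{S^a\wedge U}$ factors equivariantly as
\[
\Delta_k(S^a\wedge U)\longrightarrow(\Delta_kS^a)\wedge U^{\wedge k}\xrightarrow{\ \delta_{S^a}\wedge\,\mathrm{id}\ }(S^a)^{\wedge k}\wedge U^{\wedge k},
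\]
and is therefore null. An iterate of $v$ is a $T(n)$-equivalence $S^a\wedge U\to U$. By Lemma \ref{lem:invariance} it induces an equivalence of arrows $\delta_{S^a\wedge U}\simeq\delta_U$ in $\Fun(B\Sigma_k,\Sp_{T(n)})$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:split}]
By the periodicity theorem \cite{HS}, the type $n$ spectrum $V\otimes V^\vee$ has a $v_n$-self map of some degree $d>0$. Its cofiber has type $n+1$, so it is a $T(n)$-equivalence. By the Freudenthal suspension theorem we can find an integer $m\geq1$, a finite pointed complex $U$ with $\Sigma^\infty U\simeq\Sigma^m(V\otimes V^\vee)$, and maps of pointed spaces
\[
c\colon S^m\to U,\qquad v\colon\Sigma^dU\to U,
\]
which stabilize to the $m$-fold suspensions of $\coev$ and of the self map. This $m$ depends only on $V$.

By naturality and Proposition \ref{prop:null}, the composite
\begin{equation}\label{eq:natural}
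c^{\wedge k}\circ\delta_{S^m}\simeq\delta_U\circ\Delta_k(c)
\end{equation}
is null in $\Fun(B\Sigma_k,\Sp_{T(n)})$, and hence in $\Fun(B\Sigma_k,\C)$. Since $W=V\otimes Z$, the map $c\otimes W$ is a split monomorphism in $\C$. The $k$th tensor power is a symmetric monoidal functor $\C\to\Fun(B\Sigma_k,\C)$, so $c^{\wedge k}\otimes W^{\otimes k}\simeq(c\otimes W)^{\otimes k}$ is an equivariantly split monomorphism. Tensoring \eqref{eq:natural} with $W^{\otimes k}$ now shows that $\delta_{S^m}\otimes W^{\otimes k}$ is null, and Lemma \ref{lem:duality} gives the section. For the last assertion, take homotopy orbits and sum over $k$.
\end{proof}

\section{Commutative Envelopes}\label{sec:envelopes}

In this section we show that, for quotients by maps out of multiples of $V$, an $\bE_m$-algebra suffices to produce a Thom isomorphism for the $\bE_\infty$-quotient. Combined with Burklund's theorem, this proves Theorem \ref{thm:envelope}. We fix a $T(n)$-local category $\C$ and an integer $m$ as in Theorem \ref{thm:split}.

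\subsection{Commutative quotients}

\begin{notation}
For $Q\in\C$ we write
\[
D^m_k(Q)=(\Conf_k(\bR^m)_+\otimes Q^{\otimes k})_{h\Sigma_k}\qquad\text{and}\qquad D^\infty_k(Q)=(Q^{\otimes k})_{h\Sigma_k}
\]
for the weight $k$ summands of the free $\bE_m$-algebra and the free $\bE_\infty$-algebra on $Q$. We say that a map $g\colon Y\to\unit$ is \emph{null in} an algebra $B$ if its composite with the unit of $B$ is null.
\end{notation}

\begin{construction}\label{cons:quotient}
Let $g\colon Y\to\unit$ be a map in $\C$, and regard $X=\cofib(g)$ as an $\bE_0$-algebra. Let $\unit\quot g$ be the free commutative algebra on this $\bE_0$-algebra. A map from $\unit\quot g$ to a commutative algebra $A$ is the same as a nullhomotopy of $g$ in $A$. Equivalently, $\unit\quot g\simeq\unit\otimes_{\Sym Y}\unit$, where the two maps out of $\Sym Y$ are induced by $g$ and by $0$. Thus $\unit\quot g$ is compact in $\CAlg(\C)$ if $Y$ is compact.

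We need a filtered version. Let $\Fil(\C)=\Fun(\mathbb N,\C)$ be the category of increasingly filtered objects, with Day convolution. Objects of $\C$ are regarded as constant filtered objects, and $Q(k)$ denotes $Q$ placed in filtrations $\geq k$. Put $Q=\Sigma Y$ and consider the $\bE_0$-algebra
\[
X^\bullet=(\unit\to X\xrightarrow{=}X\xrightarrow{=}\cdots).
\]
The cofiber of its unit is a map $q\colon X^\bullet\to Q(1)$. For $r\in\{m,\infty\}$ let $A_r^\bullet$ be the free $\bE_r$-algebra on the $\bE_0$-algebra $X^\bullet$. The universal property gives a map $A_m^\bullet\to A_\infty^\bullet$.

The colimit and associated graded functors are symmetric monoidal and preserve colimits, so they commute with these free constructions. In particular the colimit of $A_\infty^\bullet$ is $\unit\quot g$. Moreover, $\gr X^\bullet$ is the free $\bE_0$-algebra on $Q$ in degree $1$, so $\gr A_r^\bullet$ is the free $\bE_r$-algebra on $Q$ in degree $1$. We obtain $A_r^0\simeq\unit$ and cofiber sequences
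\begin{equation}\label{eq:filtration}
A_r^{k-1}\longrightarrow A_r^k\longrightarrow D_k^r(Q)\xrightarrow{\ \partial_k^r\ }\Sigma A_r^{k-1}.
\end{equation}
The map from the sequence for $r=m$ to that for $r=\infty$ is the projection $D_k^m(Q)\to D_k^\infty(Q)$ on the third term.
\end{construction}

\subsection{The Thom isomorphism}

The following lemma is the usual shearing argument, and holds for any $Y$.

\begin{lemma}\label{lem:shear}
If $g$ is null in an $\bE_m$-algebra $B$, then $B\otimes\partial_k^m$ is null for all $k\geq1$.
\end{lemma}
\begin{proof}
A nullhomotopy determines a map of filtered $\bE_0$-algebras $h\colon X^\bullet\to B$. Let $P=\bigoplus_kD_k^m(Q)(k)$ be the free $\bE_m$-algebra on $Q(1)$ in $\Fil(\C)$. Consider the sum of the two maps
\[
X^\bullet\xrightarrow{\ h\ }B\longrightarrow B\otimes P\qquad\text{and}\qquad X^\bullet\xrightarrow{\ q\ }Q(1)\longrightarrow P\longrightarrow B\otimes P.
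\]
The first is unital, and the second comes with a nullhomotopy on $\unit$. The sum is therefore a map of $\bE_0$-algebras, and it extends to a map of $\bE_m$-algebras $\theta\colon A_m^\bullet\to B\otimes P$.

Since $\gr^1B=0$, the first summand does not contribute to the restriction of $\gr\theta$ to the generator $Q$. As $\gr A_m^\bullet$ is free on this generator, $\gr\theta$ is homotopic to the map $\gr P\to B\otimes\gr P$ induced by the unit of $B$. The $B$-linear extension $B\otimes A_m^\bullet\to B\otimes P$ of $\theta$ is thus an equivalence on associated gradeds. Our filtrations start in degree $0$, so it is an equivalence of filtered objects. The filtration of $B\otimes P$ is split, which proves the claim.
\end{proof}

\begin{theorem}\label{thm:thom}
Let $g\colon Y\to\unit$ be a map with $Y\simeq V\otimes Z$, and suppose that $g$ is null in an $\bE_m$-algebra $B$. Then there is an equivalence
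\[
B\otimes(\unit\quot g)\simeq\bigoplus_{k\geq0}B\otimes D_k^\infty(\Sigma Y)
\]
under which $B\to B\otimes(\unit\quot g)$ is the inclusion of the summand $k=0$.
\end{theorem}
\begin{proof}
By the naturality of \eqref{eq:filtration}, the composite
\[
D_k^m(Q)\longrightarrow D_k^\infty(Q)\xrightarrow{\ \partial_k^\infty\ }\Sigma A_\infty^{k-1}
\]
factors through $\partial_k^m$. It therefore becomes null after tensoring with $B$, by Lemma \ref{lem:shear}. Theorem \ref{thm:split}, applied to $Q\simeq V\otimes\Sigma Z$, shows that the first map is a split epimorphism. Hence $B\otimes\partial_k^\infty$ is null for all $k\geq1$. The filtration of $B\otimes A_\infty^\bullet$ therefore splits, and we pass to the colimit.
\end{proof}

\begin{remark}
One may take for $B$ the colimit of $A_m^\bullet$, which is the $\bE_m$-quotient of $\unit$ by $g$. It follows that the $\bE_m$-quotient and the $\bE_\infty$-quotient generate the same thick tensor ideal. In particular, one vanishes if and only if the other does.
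\end{remark}

\subsection{Construction of the envelope}

\begin{recollection}\label{rec:burklund}
Let $\iota\colon J\to\unit$ be a map in a stably symmetric monoidal $\infty$-category whose cofiber admits a right unital multiplication, that is, is a weak ring. By \cite[Theorem 1.5]{Bur}, for every $j\geq m+1$ the canonical map $\unit\to\cofib(\iota^{\otimes j})$ is the unit of an $\bE_m$-algebra structure.
\end{recollection}

\begin{proof}[Proof of Theorem \ref{thm:envelope}]
Put $N=m+1$ and define
\begin{equation}\label{eq:envelope}
g=\iota^{\otimes N}\otimes\ev\colon J^{\otimes N}\otimes V\otimes V^\vee\longrightarrow\unit,\qquad A=\unit\quot g.
\end{equation}
By Recollection \ref{rec:burklund}, $B=\cofib(\iota^{\otimes N})$ is an $\bE_m$-algebra, and $g$ is null in $B$. Theorem \ref{thm:thom} shows that $B\to B\otimes A$ is a split monomorphism. Since $R$ is a weak ring, $R\otimes\iota$ is null, and so $R\to R\otimes B$ is a split monomorphism as well. The composite $R\to R\otimes B\to R\otimes B\otimes A$ is then split and factors through $R\otimes A$. This proves (a).

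As $g$ is null in the algebra $A$, the map $A\otimes g$ is null. Now $V\otimes g$ is the composite of the split epimorphism $V\otimes J^{\otimes N}\otimes\ev$ with $V\otimes\iota^{\otimes N}$. Hence $A\otimes V\otimes\iota^{\otimes N}$ is null, which is (b).

By (a), $R\otimes V$ lies in the thick tensor ideal generated by $A\otimes V$. By (b), $A\otimes V$ is a retract of $A\otimes V\otimes B$. The object $B$ has a finite filtration with quotients $J^{\otimes i}\otimes R$ for $0\le i<N$, so $A\otimes V$ lies in the thick tensor ideal generated by $R\otimes V$. The assertion about Bousfield classes follows because $V\otimes-$ is conservative.
\end{proof}

\begin{remark}
For $n\geq1$ the factor $V$ cannot be omitted. The element $p$ acts nilpotently on every object in the thick tensor ideal generated by $K(n)$. It does not do so on any nonzero $T(n)$-local commutative ring spectrum, since such a ring maps to some $E_n(k)$ by \cite{BSY}.
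\end{remark}

\section{Geometric Points}\label{sec:points}

We now apply Theorem \ref{thm:envelope} to rigid 2-rings. We first study Nullstellensatzian-like 2-rings, then classify geometric points, and finally draw the consequences for nilpotence and for closed subsets.

\subsection{Nullstellensatzian-like 2-rings}

\begin{recollection}\label{rec:NS}
Let $\K$ be a rigid 2-ring. The $\infty$-category $\CAlg(\K_{T(n)})$ is compactly generated. An algebra $A$ vanishes if and only if the map $V\to V\otimes A$ is null. As $V$ is compact, a filtered colimit of nonzero algebras is nonzero. The small object argument of \cite[Appendix A]{BSY} therefore shows that every nonzero algebra in $\K_{T(n)}$ maps to a Nullstellensatzian one. If $A$ is Nullstellensatzian, then $\K\to\K_A$ is a geometric point of height $n$, by Recollection \ref{rec:local}.
\end{recollection}

\begin{proposition}\label{prop:phantom}
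Let $\F$ be Nullstellensatzian-like of height $n$, and let $R\in\F_{T(n)}$ be a nonzero weak ring. Then the map $g\colon Y\to\unit$ of \eqref{eq:envelope} is phantom. More generally, $M\otimes g$ is phantom for every $M\in\F_{T(n)}$.
\end{proposition}
\begin{proof}
The envelope $A=\unit\quot g$ is nonzero, because $R$ is a retract of $R\otimes A$. Let $z\to Y$ be a map with $z$ compact, and let $g_z\colon z\to\unit$ be its composite with $g$. The algebra $\unit\quot g_z$ is compact. It maps to $A$, so it is nonzero. It therefore admits an algebra map to $\unit$, which is to say that $g_z$ is null.

For the second claim, write $M$ as a filtered colimit of compact objects. A map $z\to M\otimes Y$ with $z$ compact factors through $c\otimes Y$ for a compact, hence dualizable, object $c$. The adjoint map $z\otimes c^\vee\to Y$ has compact source, so its composite with $g$ is null. It follows that $z\to c\otimes Y\to c$ is null.
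\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:fields}]
(a) Let $R$ be a nonzero weak ring, and suppose that $M\otimes R=0$. Then $M\otimes\iota^{\otimes N}$ is an equivalence. Thus
\[
M\otimes V\otimes g\simeq(M\otimes\iota^{\otimes N})\otimes(V\otimes\ev)
\]
is a split epimorphism onto $M\otimes V$. It is phantom by Proposition \ref{prop:phantom}. So $M\otimes V$ receives no nonzero map from a compact object, and $M=0$. Applying this to a nonzero idempotent algebra $R$ and the fiber $M$ of its unit shows that $R\simeq\unit$.

(b) Every $x\in\F$ is $T(n)$-local in $\Ind(\F)$, being the internal hom from $x^\vee$ to the unit. Hence $\F\to\F_{T(n)}$ is fully faithful. If $x\neq0$, then $x\otimes x^\vee$ is a nonzero weak ring, and (a) gives $x\otimes y\neq0$ for all $y\neq0$. Thus $\F$ is local.

The unit is $L_n^f$-local, so all primes of $\F$ have height at most $n$. Since $V\neq0$ in $\F$, the zero ideal has height $n$, and by Recollection \ref{rec:hom}(c) there is a homological prime over it. Let $\fb$ and $\fb'$ be homological primes of height $n$. By Lemma \ref{lem:height}, the weak rings $LE_\fb$ and $LE_{\fb'}$ are nonzero. By (a) we have $L(E_\fb\otimes E_{\fb'})\neq0$, so $\fb=\fb'$ by Recollection \ref{rec:hom}(b).

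(c) Let $S=\End_\F(\unit)$, a nonzero $T(n)$-local commutative ring spectrum. The symmetric monoidal left adjoint $\Mod_S(\Sp_{T(n)})\to\F_{T(n)}$ sends the compact generator $S\otimes V$ to the compact object $V$, and induces an equivalence on its endomorphisms. It is therefore fully faithful and preserves compact objects. The induced functor on commutative algebras is then fully faithful, and it preserves both compact objects and nonzero objects. Hence $S$ is Nullstellensatzian in $\CAlg(\Sp_{T(n)})$. By \cite[Theorem A]{BSY}, such rings are exactly the Lubin--Tate theories of algebraically closed fields.
\end{proof}

\subsection{Existence and uniqueness of points}

For a geometric point $\xi\colon\K\to\F$ of height $n$, Theorem \ref{thm:fields}(b) and Recollection \ref{rec:hom}(d) give
\begin{equation}\label{eq:support}
\Supp_n(\xi_*\unit)=\{\fb_\xi\}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:points}]
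Let $\fb\in\Spc^h_n\K$. The weak ring $R=LE_\fb$ is nonzero by Lemma \ref{lem:height}. Let $A_0\in\CAlg(\K_{T(n)})$ be a commutative envelope of $R$. It is nonzero, so it maps to a Nullstellensatzian algebra $A$. Since $A$ is a retract of $A\otimes A_0$, and $A_0$ has the Bousfield class of $R$, we have $A\otimes R\neq0$ in $\K_{T(n)}$. Lemma \ref{lem:height} gives $\fb\in\Supp_n(A)$. The geometric point $\xi\colon\K\to\K_A$ satisfies $\xi_*\unit=A$, and so $\fb_\xi=\fb$ by \eqref{eq:support}.

Now let $\xi\colon\K\to\F$ and $\xi'\colon\K\to\F'$ be geometric points of height $n$. A map between Nullstellensatzian-like 2-rings of height $n$ matches up their unique primes of height $n$. Hence points with a common refinement determine the same prime of $\K$.

Conversely, suppose that $\fb_\xi=\fb_{\xi'}$, and form the pushout $\mathcal L=\F\otimes_\K\F'$, which is again rigid. By rigidity, the right adjoints $\xi_*$ and $\xi'_*$ preserve colimits and are $\Ind(\K)$-linear. The right adjoint of $\Ind(\K)\to\Ind(\mathcal L)$ is therefore their tensor product over $\Ind(\K)$, and it sends the unit to $\xi_*\unit\otimes\xi'_*\unit$. The support of this algebra contains $\fb_\xi$. By Recollection \ref{rec:hom}(d), $\mathcal L$ has a homological prime of height $n$. By the first part of the proof it has a geometric point of height $n$, and this is a common refinement of $\xi$ and $\xi'$.
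\end{proof}

\begin{corollary}\label{cor:stalk}
Let $\cP\in\Spc\K$ have finite height $n$. Then there is a conservative map of 2-rings $\K/\cP\to\F$ with $\F$ Nullstellensatzian-like of height $n$. The induced map $\Spec\F\to\Spec\K$ sends the closed point to $\cP$.
\end{corollary}
\begin{proof}
Choose $\fb$ with $\phi(\fb)=\cP$, and choose $\xi\colon\K\to\F$ with $\fb_\xi=\fb$. By Theorem \ref{thm:fields}(b) and the naturality of $\phi$, the kernel of $\xi$ is $\cP$. The induced functor on $\K/\cP$ is conservative, because $y\oplus\Sigma y$ lies in the image of $\K$ for every $y\in\K/\cP$.
\end{proof}

\subsection{Nilpotence and closed subsets}

\begin{proof}[Proof of Corollary \ref{cor:nilp}]
By duality we may assume that $f$ has source $\unit$.

(a) If $T(n)\otimes f^{\otimes j}$ is null, then so is $V\otimes\xi(f)^{\otimes j}$, because the objects of $\F$ are $L_n^f$-local. Conversely, suppose that $T(n)\otimes f^{\otimes j}$ is never null. Lemma \ref{lem:mono} provides $\fb$ of height $n$ such that $E_\fb\otimes f$ is a split monomorphism. Then $E_\fb\otimes f^{\otimes j}$ is a split monomorphism for all $j$. Choose $\xi$ with $\fb_\xi=\fb$. By \eqref{eq:support} and the projection formula,
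\[
\xi_*(V\otimes\xi E_\fb)\simeq V\otimes E_\fb\otimes\xi_*\unit\neq0.
\]
Thus $V\otimes\xi(f)^{\otimes j}\otimes\xi E_\fb$ is a split monomorphism with nonzero source, and $V\otimes\xi(f)^{\otimes j}$ is never null.

(b) Only one direction needs proof. If $f$ is not $\otimes$-nilpotent, apply Lemma \ref{lem:mono} with $T=\unit$. The resulting prime $\fb$ has some height $i\le n$. Choose a geometric point $\xi$ of height $i$ with $\fb_\xi=\fb$. As before, $\xi(f)^{\otimes j}\otimes\xi E_\fb$ is a split monomorphism with nonzero source for all $j$.
\end{proof}

In the constructible topology of \cite[Appendix A]{BSY}, the closed sets of geometric points are the images of maps of commutative algebras. The envelope describes these sets without reference to commutativity.

\begin{corollary}\label{cor:closed}
For a subset $Z\subseteq\Spc^h_n\K$, the following are equivalent:
\begin{enumerate}
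\item $Z=\Supp_n(R)$ for a weak ring $R\in\Ind(\K)$;
\item $Z=\Supp_n(A)$ for a commutative algebra $A\in\CAlg(\K_{T(n)})$;
\item $Z$ is the image of $\Spc^h_n\K'$ for a map of rigid 2-rings $\K\to\K'$.
\end{enumerate}
If $Z$ is the preimage of $\supp x$ for some $x\in\K$, then $A$ can be chosen compact.
\end{corollary}
\begin{proof}
For (a)$\Rightarrow$(b), let $A$ be a commutative envelope of $LR$. It has the same Bousfield class as $LR$, so $\Supp_n(A)=\Supp_n(R)$ by Lemma \ref{lem:height}. For (b)$\Rightarrow$(c) take $\K'=\K_A$, and for (c)$\Rightarrow$(a) take the pushforward of the unit; both implications follow from Recollection \ref{rec:hom}(d). If $R=x\otimes x^\vee$, then the source of the map $g$ in \eqref{eq:envelope} is compact, and hence so is $A$.
\end{proof}

\begin{warning}\label{warn:infinite}
The results above are optimal in two respects. First, for $n\geq1$ the spectrum of $\F$ is never a single point: by Theorem \ref{thm:fields}(c) it contains primes of every height $i\le n$. By \cite{Hahn} the same holds for any rigid 2-ring with a prime of height $n$, so the primes of lower height cannot be avoided.

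Second, there is no analogue at height $\infty$. All primes of an $\mathbb F_p$-linear 2-ring have that height, so such an analogue would realize each of them by a 2-ring with a one-point spectrum. A counterexample is given in \cite[\S6]{BHR}.
\end{warning}

\begin{thebibliography}{ABCSS25}

\bibitem[ABCSS25]{ABCSS} K.~Aoki, T.~Barthel, A.~Chedalavada, T.~Schlank, and G.~Stevenson, \emph{Higher Zariski geometry}, arXiv:2508.11621.

\bibitem[Bal10]{BalICM} P.~Balmer, \emph{Tensor triangular geometry}, Proceedings of the International Congress of Mathematicians (Hyderabad, 2010), Vol.~II, 85--112.

\bibitem[Bal20a]{BalSupp} P.~Balmer, \emph{Homological support of big objects in tensor-triangulated categories}, J.~\'Ec. polytech. Math. \textbf{7} (2020), 1069--1088.

\bibitem[Bal20b]{BalNil} P.~Balmer, \emph{Nilpotence theorems via homological residue fields}, Tunis. J. Math. \textbf{2} (2020), 359--378.

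\bibitem[BKS19]{BKS} P.~Balmer, H.~Krause, and G.~Stevenson, \emph{Tensor-triangular fields: ruminations}, Selecta Math. (N.S.) \textbf{25} (2019), Paper No.~13.

\bibitem[BS17]{BS} P.~Balmer and B.~Sanders, \emph{The spectrum of the equivariant stable homotopy category of a finite group}, Invent. Math. \textbf{208} (2017), 283--326.

\bibitem[BHR26]{BHR} T.~Barthel, L.~Hyslop, and M.~Ramzi, \emph{Geometric points in tensor triangular geometry}, arXiv:2603.25664.

\bibitem[BR20]{BR} M.~Behrens and C.~Rezk, \emph{The Bousfield--Kuhn functor and topological Andr\'e--Quillen cohomology}, Invent. Math. \textbf{220} (2020), 949--1022.

\bibitem[Bur22]{Bur} R.~Burklund, \emph{Multiplicative structures on Moore spectra}, arXiv:2203.14787.

\bibitem[BSY22]{BSY} R.~Burklund, T.~M.~Schlank, and A.~Yuan, \emph{The chromatic Nullstellensatz}, arXiv:2207.09929.

\bibitem[Hah16]{Hahn} J.~Hahn, \emph{On the Bousfield classes of $H_\infty$-ring spectra}, arXiv:1612.04386.

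\bibitem[Heu21]{Heuts} G.~Heuts, \emph{Lie algebras and $v_n$-periodic spaces}, Ann. of Math. (2) \textbf{193} (2021), 223--301.

\bibitem[HS98]{HS} M.~J.~Hopkins and J.~H.~Smith, \emph{Nilpotence and stable homotopy theory II}, Ann. of Math. (2) \textbf{148} (1998), 1--49.

\bibitem[Hys26]{Hys} L.~Hyslop, \emph{A nilpotence theorem for rational rigid 2-rings of moderate growth}, arXiv:2605.24637.

\bibitem[Kuh04]{Kuhn04} N.~J.~Kuhn, \emph{Tate cohomology and periodic localization of polynomial functors}, Invent. Math. \textbf{157} (2004), 345--370.

\bibitem[Kuh06]{Kuhn06} N.~J.~Kuhn, \emph{Localization of Andr\'e--Quillen--Goodwillie towers, and the periodic homology of infinite loopspaces}, Adv. Math. \textbf{201} (2006), 318--378.

\bibitem[LMS86]{LMS} L.~G.~Lewis, Jr., J.~P.~May, and M.~Steinberger, \emph{Equivariant stable homotopy theory}, Lecture Notes in Math. \textbf{1213}, Springer, 1986.

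\bibitem[Lur17]{HA} J.~Lurie, \emph{Higher algebra}, 2017.

\end{thebibliography}

\end{document}
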